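\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\OG}{\mathrm O}
\newcommand{\OGP}{\mathrm O^{\mathcal P}}
\newcommand{\Nef}{\mathrm{Nef}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\aut}{\mathrm{aut}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\BP}{1_{\mathrm{BP}}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Automorphism groups of Enriques surfaces]
{Nef cones and automorphism groups of all complex Enriques surfaces}
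\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every complex Enriques surface we compute the volume of the nef cone modulo the automorphism group. This volume takes exactly $111$ values. We also show that there are exactly $172$ root invariants, $172$ nef cones, and $201$ possibilities for the automorphism group together with its action on the nef cone.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Namikawa~\cite{Na}, the automorphism group of a complex Enriques surface $Y$ has a rational polyhedral fundamental domain on the effective nef cone. Both the cone and the group jump as $Y$ moves in moduli. The volume of the quotient measures the combined effect.

Let $S_Y$ be the numerical lattice of $Y$, let $\Nef_Y$ be the nef-and-big cone, and let $\aut(Y)$ be the image of $\Aut(Y)$ in $\OG(S_Y)$. The mirrors of the $(-2)$-vectors of $S_Y$ cut the positive cone into \emph{Vinberg chambers}, and $\vol(\Nef_Y/\aut(Y))$ is the number of $\aut(Y)$-orbits of Vinberg chambers in $\Nef_Y$. For very general $Y$, the work of Barth--Peters~\cite{BP} gives the value
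\[
\BP:=2^{21}\cdot3^5\cdot5^2\cdot7\cdot17\cdot31 .
\]
Brandhorst--Shimada~\cite[Theorem 3.4]{BS} expressed the volume through a finite group of isometries, assuming that $\pm1$ are the only Hodge isometries of the transcendental lattice of the $K3$ cover. For their $(\tau,\bar\tau)$-generic surfaces they evaluated it as $c\cdot\BP/|W(R_\tau)|$ with $c\in\{1,2\}$ \cite[Theorem 1.18]{BS}. Brandhorst--Gonz\'alez-Alonso~\cite{BG1} then showed that the volume is always $\BP/|\overline G_Y|$, where $\overline G_Y\subset\OG(S_Y/2S_Y)$ is the \emph{Vinberg group}. They also counted elliptic fibrations and smooth rational curves in terms of $\overline G_Y$ and Nikulin's root invariant \cite{BG1,BG2}; see also~\cite{BMS}. These formulas take the two invariants as input, and so they leave the following questions.
\begin{itemize}
\item Which volumes occur, and which is the smallest?
\item Which root invariants occur?
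\item How many nef cones and automorphism groups are there?
\end{itemize}
We answer them for all Enriques surfaces over $\C$, with no genericity assumption and no machine computation. We do not treat positive characteristic.

\subsection{Definition of the type of an Enriques surface}\label{ss:type}
Let $\pi\colon X\to Y$ be the $K3$ cover, $\omega$ a non-zero holomorphic $2$-form on $X$, and $N\subset H^2(X,\Z)$ the orthogonal complement of $\pi^*S_Y$. We equip $N$ with $-\frac12$ times the cup product, written $(x,y)$, and call $x^2=(x,x)$ the \emph{norm} of $x$. Accordingly our ADE-lattices are \emph{positive} definite, and their roots have norm $2$. Put $\Lambda_0:=\{x\in N\mid (x,N)\subset\Z\}$. The unimodular lattice $H^2(X,\Z)$ gives an identification
\begin{equation}\label{eq:A}
A:=\Lambda_0/2N\;\cong\;S_Y/2S_Y ,
\end{equation}
under which $x$ and $r$ correspond if and only if $(\pi^*r+x)/2\in H^2(X,\Z)$.

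\begin{definition}
Let $R$ be the ADE-lattice generated by the vectors of norm $2$ in $\Lambda_0\cap\omega^\perp$, and let $H$ be the kernel of $R/2R\to A$. The isomorphism class of $(R,H)$ is the \emph{root invariant} of $Y$ (Nikulin~\cite{Ni}). The \emph{index} $I$ of $Y$ is the order of the image of $\Aut(Y)$ in $\mathrm{GL}(H^0(Y,2K_Y))$. The \emph{type} of $Y$ is $(R,H,I)$.
\end{definition}

Let $R$ be any ADE-lattice of rank at most $10$. A \emph{word} is an element $x\in R^\vee/R$ with $2x=0$. Multiplication by $2$ identifies the group of words with the radical of the bilinear form on $R/2R$, and in this way we regard $H$ as a group of words. The \emph{support} of a word $x$ is the sum of the components of $R$ on which it is non-zero. Its \emph{weight} $|x|$ is the minimal norm of a representative. Weights add over components, and the non-zero words of the components have the following weights:
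\[
A_{2k-1}:\ k/2,\qquad D_{2k+1}:\ 1,\qquad D_{2k}:\ 1,\ k/2,\ k/2,\qquad E_7:\ 3/2 .
\]
Let $\alpha(R)$ be the maximal number of pairwise non-adjacent vertices in the Dynkin diagram. We call $R$ \emph{obstructed} if it has no component $A_1,A_5,A_9,D_6,D_{10},E_7$, and the number of its components of types $A_2,A_3,A_4,A_{10},D_4,D_5,E_6$ is odd.

\subsection{Main results}
We start with the volume.

\begin{theorem}\label{thm:vol}
Let $Y$ be any complex Enriques surface, of type $(R,H,I)$. Then
\[
\vol(\Nef_Y/\aut(Y))=\frac{c}{I\cdot|W(R)|}\cdot\BP ,
\]
where $c$ is the number of numerically trivial automorphisms of $Y$. If $R=E_8$ and $I>1$, then $c=4$. In all other cases, $c=2$ if $R$ has a component $E_8$ or $H$ contains a word with support $D_8$ or $E_7+A_1$, and $c=1$ otherwise.

The volumes that occur are exactly the $111$ numbers $\BP/(2^am)$ with $(m,a)$ in Table~\ref{tab:vol}. In particular
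\[
\vol(\Nef_Y/\aut(Y))\ \ge\ 2^7\cdot17\cdot31=67456,
\]
with equality exactly for the types $(E_8+A_1,0,1)$ and $(E_8,0,4)$.
\end{theorem}

\begin{table}
{\footnotesize
\begin{tabular}{r|p{8.6cm}|l}
$m$&lattices $R$ for which $|W(R)|$ has odd part $m$&$a$\\ \hline
1&$0\,[7]$&0--7\\
3&$A_2[5]$, $A_3[5]$, $D_4[4]$&1--12\\
9&$2A_2[4]$, $A_3{+}A_2[3]$, $2A_3[3]$, $D_4{+}A_2[2]$, $D_4{+}A_3[2]$, $2D_4$&2--13\\
15&$A_4[4]$, $D_5[3]$&3--10\\
27&$3A_2[2]$, $A_3{+}2A_2[2]$, $2A_3{+}A_2[1]$&3--8\\
45&$A_4{+}A_2[2]$, $A_5[4]$, $A_4{+}A_3[2]$, $D_5{+}A_2[2]$, $D_4{+}A_4$, $D_6[3]$, $D_5{+}A_3[1]$, $D_5{+}D_4$&4--13\\
81&$4A_2$, $A_3{+}3A_2$, $2A_3{+}2A_2$&4--6, 9\\
135&$A_4{+}2A_2[1]$, $A_5{+}A_2[2]$, $A_5{+}A_3[2]$, $D_6{+}A_2[1]$, $D_6{+}A_3[1]$&5--13\\
225&$2A_4[1]$, $D_5{+}A_4$, $2D_5$&6, 7, 10, 15\\
315&$A_6[2]$, $A_7[2]$, $D_7[2]$, $D_8[2]$&4--14, 16\\
405&$A_5{+}2A_2$, $E_6[2]$&6--9\\
675&$A_5{+}A_4[1]$&7, 8\\
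945&$A_6{+}A_2[1]$, $A_7{+}A_2[1]$&5, 6, 8, 9\\
1215&$E_6{+}A_2[1]$, $E_6{+}A_3$&8--10\\
2025&$2A_5$&9\\
2835&$A_6{+}2A_2$, $A_8[1]$, $E_7[2]$, $D_9$&6--8, 10, 11, 15\\
6075&$E_6{+}A_4$&10\\
8505&$E_7{+}A_2[1]$&11\\
14175&$A_9[1]$&8, 9\\
42525&$E_8[1]$&13, 14
\end{tabular}}
\medskip
\caption{The $111$ volumes $\BP/(2^am)$ and the $143$ lattices $R$. An entry $R'[k]$ stands for the lattices $R'+jA_1$ with $0\le j\le k$.}\label{tab:vol}
\end{table}

The list of volumes rests on the next two theorems, which determine all types.

\begin{theorem}\label{thm:root}
Let $R$ be an ADE-lattice of rank at most $10$ and $H$ a group of words. Then $(R,H)$ is the root invariant of an Enriques surface if and only if
\begin{itemize}
\item[(a)] the list of weights of the non-zero words of $H$ is empty, $(2)$, $(3)$ or $(2,2,3)$;
\item[(b)] $\alpha(R)-\dim H\le5$, and $R$ is not obstructed if equality holds;
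\item[(c)] $R$ is none of $4A_2+A_1$, $A_4+3A_2$, $A_5+2A_2+A_1$.
\end{itemize}
There are $172$ such pairs: $96$ with $H=0$, and the $58+8+10$ pairs of Table~\ref{tab:root}.
\end{theorem}

\begin{table}
{\footnotesize
\begin{tabular}{c|p{5.2cm}|p{5.4cm}}
weights&components on which $H$ is non-zero&remaining components\\ \hline
$(2)$&$4A_1$, $A_3{+}2A_1$&$0$, $A_1$, $A_2$, $2A_1$, $A_2{+}A_1$, $2A_2$, $A_3$, $A_4$\\
&$2A_3$&$0$, $A_1$, $A_2$, $2A_1$, $A_2{+}A_1$, $2A_2$\\
&$A_5{+}A_1$&$0$, $A_1$, $A_2$, $2A_1$, $A_2{+}A_1$, $A_3$, $A_4$\\
&$A_7$&$0$, $A_1$, $A_2$, $2A_1$, $A_2{+}A_1$\\
&$D_4{+}2A_1$, $D_5{+}2A_1$, $D_6{+}A_1$, $E_7{+}A_1$&$0$, $A_1$, $A_2$\\
&$D_4{+}A_3$, $D_5{+}A_3$, $D_8$&$0$, $A_1$\\
&$D_6{+}2A_1$, $D_7{+}2A_1$, $D_6{+}A_3$, $2D_4$, $D_5{+}D_4$, $2D_5$&$0$\\ \hline
$(3)$&$6A_1$, $A_3{+}4A_1$, $2A_3{+}2A_1$, $A_5{+}3A_1$, $A_5{+}A_3{+}A_1$, $2A_5$, $A_7{+}2A_1$, $A_9{+}A_1$&$0$\\ \hline
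$(2,2,3)$&$7A_1$, $A_3{+}5A_1$, $2A_3{+}3A_1$, $A_5{+}4A_1$, $A_5{+}A_3{+}2A_1$, $D_4{+}4A_1$, $D_4{+}A_3{+}2A_1$, $D_6{+}3A_1$, $D_6{+}A_3{+}A_1$, $D_8{+}2A_1$&$0$
\end{tabular}}
\medskip
\caption{Root invariants with $H\neq0$. In each row, a choice of one entry from each column determines $(R,H)$.}\label{tab:root}
\end{table}

\begin{theorem}\label{thm:index}
The index is $1$, $2$ or $4$. Index $1$ occurs with every root invariant except the four with $R=2A_3+2A_2$, $2A_5$, $2D_5$, $D_8+2A_1$. The types with $I>1$ are the $27+6$ types of Table~\ref{tab:index}. Hence there are exactly $201$ types.
\end{theorem}

\begin{table}
{\footnotesize
\begin{tabular}{c|p{7.2cm}|l}
weights&$I=2$&$I=4$\\ \hline
$H=0$&$0$, $2A_1$, $4A_1$, $2A_2$, $2A_2{+}2A_1$, $4A_2$, $2A_3$, $2A_4$, $D_4$, $D_6$, $E_8$&$0$, $4A_1$, $4A_2$, $D_4$, $E_8$\\
$(2)$&$\{4A_1\}$, $\{4A_1\}{+}2A_1$, $\{4A_1\}{+}2A_2$, $\{2A_3\}$, $\{2A_3\}{+}2A_1$, $\{2A_3\}{+}2A_2$, $\{D_4{+}2A_1\}$, $\{D_6{+}2A_1\}$, $\{D_8\}$, $\{2D_4\}$, $\{2D_5\}$&\\
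$(3)$&$6A_1$, $2A_3{+}2A_1$, $2A_5$&\\
$(2,2,3)$&$D_4{+}4A_1$, $D_8{+}2A_1$&$D_4{+}4A_1$
\end{tabular}}
\medskip
\caption{Types with $I>1$. Braces mark the support of the word.}\label{tab:index}
\end{table}

The type determines much more than the volume.

\begin{theorem}\label{thm:rigid}
Let $Y$ and $Y'$ be Enriques surfaces.

{\rm(1)} There is an isometry $S_Y\to S_{Y'}$ mapping $\Nef_Y$ onto $\Nef_{Y'}$ if and only if $Y$ and $Y'$ have the same root invariant.

{\rm(2)} There is such an isometry that is equivariant for some isomorphism $\Aut(Y)\cong\Aut(Y')$ if and only if $Y$ and $Y'$ have the same type.
\end{theorem}

Several parts of this picture were known. Surfaces with $R=0$ are treated in \cite{BP,Ma}, surfaces with finite automorphism group in \cite{Ni,Ko}, and surfaces of zero entropy in~\cite{MMV}. Shimada~\cite{Sh} classified ADE-configurations of smooth rational curves, and the generic surfaces of~\cite{BS} are built from his list. The description of $c$ recovers results of Mukai--Namikawa~\cite{MN} and Mukai~\cite{Mu2}. Ohashi~\cite{Oh} classified the actions on $H^0(Y,2K_Y)$ of automorphisms of finite order. The divisibility $I\mid4$ is a quick consequence of Borcherds' automorphic form~\cite{Bo}, so the substance of Theorem~\ref{thm:index} is its list. We use Allcock's description of the periods by an odd unimodular lattice~\cite{Al}; the idea of reading the root system of $Y$ in that lattice appears in Mukai's lecture~\cite{Mu1}.

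\subsection{The plan of the paper}
Section~\ref{s:lat} contains the lattice theory: an existence result for embeddings and an equivariant Witt theorem. In Section~\ref{s:cone} we describe $\Aut(Y)$ through the stabilizer of the period. Theorems~\ref{thm:root} and~\ref{thm:index} are proved in Sections~\ref{s:root} and~\ref{s:index}, and Theorems~\ref{thm:vol} and~\ref{thm:rigid} in Section~\ref{s:proofs}. Section~\ref{s:ex} compares our lists with known examples.

\section{Lattices, words and Hermitian forms}\label{s:lat}

\subsection{The lattice $\Lambda$}
With our scaling, $N=(\Z e+\Z f)\oplus L$, where $e^2=f^2=0$, $(e,f)=1/2$, and $L$ is even unimodular of signature $(9,1)$; see \cite[Chapter VIII]{BHPV}. All norms in $N$ are integers. We have $\Lambda_0=N^\vee=(2\Z e+2\Z f)\oplus L$. Hence $A=L/2L$, and $q(x)=x^2/2\bmod 2$ makes it a quadratic space of dimension $10$ and Arf invariant $0$, for which \eqref{eq:A} is an isometry. Following~\cite{Al}, put
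\[
\Lambda:=\Z(e+f)\oplus\Z(e-f)\oplus L .
\]
This is an odd unimodular lattice of signature $(10,2)$. Its even sublattice is $\Lambda_0$, and $\Lambda\setminus\Lambda_0$ is the set of vectors of odd norm in $N$. Thus $\OG(N)=\OG(\Lambda)$.

The vector $\kappa:=2e$ is characteristic in $\Lambda$, and $2N=2\Lambda+\Z\kappa$. So $x\in N\setminus\Lambda$ if and only if $2x$ is a characteristic vector of $\Lambda$. Such an $x$ has even norm, so characteristic vectors have norm divisible by $8$.

\subsection{Words}
Let $R$ be an ADE-lattice of rank at most $10$. The following two facts are checked on each component. The group of words has dimension $2\alpha(R)-\rank R$. For any words $x,y$,
\begin{equation}\label{eq:three}
|x|+|y|+|x+y|\le\alpha(R).
\end{equation}
Equality holds if and only if every component is either an $A_{2k-1}$ on which $x,y$ do not both vanish, or a $D_{2k}$ on which they are independent. In particular $|x|\le\alpha(R)/2$.

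\begin{lemma}\label{lem:b}
Let $H$ be a group of words of integral weight. The quadratic space $Q=(R/2R)/H$ embeds isometrically into $A$ if and only if condition {\rm(b)} of Theorem~\ref{thm:root} holds.
\end{lemma}

\begin{proof}
For a word $x$ we have $q(2x)=2|x|\bmod 2$. So $q$ descends to $Q$, and it vanishes on the radical if and only if $R$ has no component $A_1,A_5,A_9,D_6,D_{10},E_7$. An even lattice of odd determinant has Arf invariant $0$ if and only if its determinant is $\pm1\bmod 8$. A complement to the radical is given by $A_2$ in $A_3$ and $D_4$, by $A_4$ in $D_5$, by $A_6$ in $A_7,D_7,D_8$, and by $A_8$ in $D_9$. Therefore $R$ is obstructed if and only if $q$ vanishes on the radical and the quotient by the radical has Arf invariant $1$.

A minimal non-degenerate space containing $Q$ has dimension $\dim Q+\dim\mathrm{rad}\,Q=2(\alpha(R)-\dim H)$. Its Arf invariant is that of $Q/\mathrm{rad}\,Q$ if $q$ vanishes on the radical, and can be chosen freely otherwise. Finally, every non-degenerate space of dimension at most $8$ embeds into $A$.
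\end{proof}

\subsection{Primitive embeddings}

\begin{proposition}\label{prop:embed}
Let $S$ be a positive definite integral lattice of rank at most $10$. Suppose that for every prime $p$ we have a linear injection $\phi_p\colon S/pS\to\Lambda/p\Lambda$ preserving the bilinear forms. Suppose also that $\phi_2$ preserves norms modulo $4$, and that $s^2\equiv0\bmod8$ whenever $\phi_2(s)=\kappa$. Then there is a primitive embedding $S\hookrightarrow\Lambda$ under which $s\in S$ is characteristic in $\Lambda$ if and only if $\phi_2(s)=\kappa$.
\end{proposition}

\begin{proof}
Lift $\phi_p$ to a linear map $\phi\colon S\to\Lambda\otimes\Z_p$. The error $(x,y)-(\phi x,\phi y)$ has the form $p^k(B(x,y)+B(y,x))$ with $B$ integral and $k=1$. Since $\phi$ is primitive, there is a linear map $\psi$ with $(\phi x,\psi y)=B(x,y)$. Replacing $\phi$ by $\phi+p^k\psi$ changes the error into $-p^{2k}(\psi x,\psi y)$. This has the same form with $k+1$ in place of $k$, except when $p=2$ and $k=1$.

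In that case we need in addition that all $(\psi y)^2$ are even, that is, that all $(\kappa,\psi y)$ are even. If $\kappa$ is not in the image of $\phi_2$, this is an independent linear condition on $\psi y$, and we impose it. If $\kappa=\phi_2(s)$, then $4B(s,s)=s^2-(\phi s)^2\equiv0\bmod 8$. After adding an alternating form to $B$, all $B(s,y)$ are even, as required. In the limit we obtain a primitive isometric embedding $S\otimes\Z_p\to\Lambda\otimes\Z_p$ lifting $\phi_p$.

By the Hasse--Minkowski theorem we may assume $S\subset\Lambda\otimes\Q$. For almost all odd $p$, the lattice $\Lambda_p:=\Lambda\otimes\Z_p$ contains $S\otimes\Z_p$ primitively. For the other primes, Witt's theorem gives a lattice $\Lambda_p\subset\Lambda\otimes\Q_p$ such that $S\otimes\Z_p\subset\Lambda_p$ is isomorphic to the embedding just constructed. The lattice with completions $\Lambda_p$ is odd unimodular of signature $(10,2)$, hence isometric to $\Lambda$.
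\end{proof}

\subsection{Hermitian forms}\label{ss:herm}
Let $d\in\{2,4\}$ and $\zeta=\exp(\pi i/d)$. Put $\OO=\Z[\zeta]$, $\varpi=1-\zeta$ and $t=\varpi\bar\varpi=\varpi+\bar\varpi$. Then $\OO/\varpi=\F_2$ and $2\OO=\varpi^d\OO$. An integral lattice $T$ with an isometry $\gamma$ such that $\gamma^d=-1$ is a free $\OO$-module, with the Hermitian form
\[
h(x,y)=\sum_{k=0}^{d-1}(x,\gamma^ky)\,\zeta^k .
\]
The two forms have the same dual lattice, and $h(x,x)\equiv x^2\bmod\varpi$.

\begin{lemma}\label{lem:parity}
Let $\rank T=dn$. The cokernel of $1-\gamma$ on $T^\vee/T$ has order at most $2^n$. If equality holds, then $T$ is even.
\end{lemma}

\begin{proof}
The cokernel is a quotient of $T^\vee/\varpi T^\vee$. Equality means $T\subset\varpi T^\vee$, and then $h(x,x)\in\varpi\OO$ for all $x\in T$.
\end{proof}

Now let $T=\Lambda$. The form $h\bmod\varpi$ is non-degenerate and non-alternating. There is a vector $u$, unique and non-zero modulo $\varpi$, with $h(x,x)\equiv h(x,u)\bmod \varpi$ for all $x$, and $h(u,u)\equiv12/d\bmod\varpi$. Since $\varpi^{d-1}\equiv1+\zeta+\dots+\zeta^{d-1}\bmod2$, we have
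\begin{equation}\label{eq:u}
s\equiv u\bmod\varpi\Lambda\iff\text{$\varpi^{d-1}s$ is characteristic in $\Lambda$}.
\end{equation}
The norm of $\varpi^{d-1}u$ is therefore divisible by $8$. For $d=2$ this norm is $2h(u,u)$. For $d=4$ it is $20a-28b$, where $h(u,u)=a+b\sqrt2$ with $a$ odd. Hence
\begin{equation}\label{eq:huu}
h(u,u)\equiv0\bmod t^2\ \ (d=2),\qquad h(u,u)\equiv1+\sqrt2\bmod t^2\ \ (d=4).
\end{equation}

\begin{proposition}\label{prop:witt}
Let $\gamma,\gamma'\in\OG(\Lambda)$ satisfy $\gamma^d=\gamma'^d=-1$, and let $S,S'$ be primitive sublattices stable under $\gamma,\gamma'$, respectively. Let $\phi\colon S\to S'$ be an isometry with $\phi\gamma=\gamma'\phi$, such that $s$ is characteristic in $\Lambda$ if and only if $\phi(s)$ is. Then $\phi$ extends to an isometry of $\Lambda\otimes\Z_2$ that conjugates $\gamma$ to $\gamma'$.
\end{proposition}

\begin{proof}
Let $h',u'$ be attached to $\gamma'$. We first extend $\phi$ modulo $\varpi$; this is Witt's theorem in the form due to Pless~\cite{Pl}. By \eqref{eq:u} we obtain an isometry $\phi\colon U\to U'$ of subspaces with $u\in U$ and $\phi(u)=u'$, after adjoining $u\mapsto u'$ if necessary. Given $x\notin U$, the vectors $x'$ with $h'(x',\phi s)=h(x,s)$ for all $s\in U$ form a coset of $U'^\perp$. They satisfy $h'(x',x')=h(x,x)$, because $u\in U$. If this coset lay in $U'$, we would have $U'^\perp\subset U'$, hence $U^\perp\subset U$ by comparing radicals, and then $x\in U$. So some $x'$ lies outside $U'$, and we continue by induction.

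From now on we complete $\Lambda$ and $\OO$ at $2$. Let $\OO_0$ be the subring fixed by conjugation. From $\OO=\OO_0+\OO_0\varpi$ we get $\Tr(\varpi^k\OO)=t^{\lfloor k/2\rfloor+1}\OO_0$. Choose a basis $e_1,\dots,e_n$ such that $e_1,\dots,e_m$ is a basis of $S$ and some $e_i$ is a choice of $u$. Lift the isometry found above to a linear isomorphism extending $\phi$, and use it to pull back $h'$. Then $E:=h'-h$ vanishes on $S\times S$ and is divisible by $\varpi$, and $E(u,u)\equiv0\bmod t^2$ by \eqref{eq:huu}.

Let $B=(B_{ij})$ be a matrix over $\varpi\OO$ with $B_{ij}=E_{ij}$ for $i>j$, $B_{ij}=0$ for $i<j$, and $B_{ii}=0$ for $i\le m$. Define $\psi$ by $h(\psi e_i,e_j)=B_{ij}$; it vanishes on $S$. Pulling back $h$ by $1+\psi$ replaces $E$ by
\[
E(x,y)-B(x,y)-\overline{B(y,x)}-h(\psi x,\psi y).
\]
Say that $E$ has \emph{level $k$} if $E_{ij}\in\varpi^k\OO$ and $E_{ii}\in\Tr(\varpi^k\OO)$ for all $i,j$. In that case we choose $B_{ii}\in\varpi^k\OO$ with trace $E_{ii}$, and the new error has level $2k-1$. So the process converges to the required isometry once level $2$ is reached.

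In the first step, the new off-diagonal entries lie in $\varpi^2\OO$ for any choice of the $B_{ii}$. By the defining property of $u$, the class of $h(\psi e_i,\psi e_i)/t$ in $\F_2$ is that of $B(e_i,u)/\varpi$. If $i>m$ and $e_i\ne u$, this class does not depend on $B_{ii}$. As $\Tr(\varpi\OO)=t\OO_0$, we can then choose $B_{ii}$ so that the new $i$th diagonal entry is divisible by $t^2$. If $e_i=u$, the choice $B_{ii}=0$ has this effect. Thus level $2$ is reached.
\end{proof}

\section{The cone $\Nef_Y$ and the period}\label{s:cone}

We use the following standard facts.
\begin{itemize}
\item A vector $\omega\in\Lambda\otimes\C$ with $\omega^2=0$ and $(\omega,\bar\omega)<0$ is the period of an Enriques surface if and only if it is orthogonal to no vector of norm $1$ \cite{Na,BHPV,Al}. The lattice $\Lambda\cap\omega^\perp$ is positive definite of rank at most $10$.
\item The group $\OGP(S_Y)$ of isometries preserving the positive cone acts simply transitively on the Vinberg chambers. It maps onto $\OG(A)$, which has order $\BP$ \cite{BP,BS}.
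\item Let $\overline\Delta\subset A$ be the image of the set of roots of $R$, and $\Delta(Y)$ the set of $(-2)$-vectors of $S_Y$ with class in $\overline\Delta$. Then $\Nef_Y$ is one of the chambers cut out by $\Delta(Y)$, and the reflection group $W(Y)$ of $\Delta(Y)$ acts simply transitively on these chambers \cite[Section 3]{BG1}.
\end{itemize}
Let $\Gamma\subset\OG(\Lambda)$ be the stabilizer of $\C\omega$. It is a finite group. Define $\lambda\colon\Gamma\to\C^\times$ by $\gamma\omega=\lambda(\gamma)\omega$. The Weyl group $W:=W(R)$ is a normal subgroup of $\Gamma$ contained in $\Ker\lambda$. A bar denotes the image in $A$ or in $\OG(A)$. Put
\[
\mathcal G:=\{(g,\gamma)\in\OGP(S_Y)\times\Gamma/\{\pm1\}\mid\bar g=\bar\gamma\}.
\]
The following is a reformulation of \cite[Section 3.3]{BS} and \cite[Section 4]{BG1}; the group $\overline\Gamma$ is the Vinberg group.

\begin{proposition}\label{prop:torelli}
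The group $\Aut(Y)$ is the stabilizer of $\Nef_Y$ in $\mathcal G$. We have
\[
|\lambda(\Gamma)|=2I,\qquad|\Ker(\Gamma\to\OG(A))|=2c,\qquad\vol(\Nef_Y/\aut(Y))=\BP/|\overline\Gamma| .
\]
\end{proposition}

\begin{proof}
The pairs $(g,\gamma)\in\OG(S_Y)\times\Gamma$ with $\bar g=\bar\gamma$ are the Hodge isometries of $H^2(X,\Z)$ that commute with the covering involution $(1,-1)$. By the Torelli theorem, such a pair comes from a unique automorphism of $X$ if and only if $g$ preserves $\Nef_Y$. This proves the first assertion and the formula for $c$.

The group $\mathcal G$ preserves $\Delta(Y)$, and it contains the pair of reflections $(s_r,s_v)$ whenever $r\in\Delta(Y)$ and a root $v\in R$ have the same class. So any element of $\mathcal G$ can be moved into $\Aut(Y)$ without changing $\lambda^2$. Since $\mathcal G$ maps onto $\Gamma/\{\pm1\}$ and $\Aut(Y)$ acts on $H^0(Y,2K_Y)$ by $\lambda^2$, we get $|\lambda(\Gamma)|=2I$. It also follows that the preimage of $\overline\Gamma$ in $\OGP(S_Y)$ is $W(Y)\rtimes\aut(Y)$. The index of this group is the volume.
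\end{proof}

Fix simple roots of $R$, and let $w_0$ be the longest element of $W$.

\begin{proposition}\label{prop:Gamma}
We have $\Ker\lambda=W$ and $I\in\{1,2,4\}$. Moreover $\Gamma=W\rtimes\langle\sigma\rangle$, where $\sigma$ permutes the simple roots, $\lambda(\sigma)=\exp(\pi i/I)$ and $\sigma^I=-w_0$.
\end{proposition}

\begin{proof}
Write $\Gamma=W\rtimes C$, where $C$ stabilizes the set of simple roots. Suppose that $\gamma\in C\cap\Ker\lambda$ has prime order $p$. Let $K$ be the orthogonal complement of the fixed lattice $\Lambda^\gamma$. It lies in $\omega^\perp$, so it is positive definite of rank $n\le10$ and has no vector of norm $1$. It has no root, since $\gamma$ fixes the sum of the positive roots. The group $K^\vee/K$ is isomorphic to the discriminant group of $\Lambda^\gamma$, and $\gamma$ acts trivially on it. Hence $\det K=p^a$ with $a\le\min(n/(p-1),12-n)$.

The minimal norm $\mu$ of $K$ satisfies $\mu^n\le h_n\det K$, where $h_n$ is the $n$th power of Hermite's constant. We have $h_1,\dots,h_8=1,\frac43,2,4,8,\frac{64}3,64,256$, and Mordell's inequality gives $h_9<2^{11}$ and $h_{10}<2^{13}$; see~\cite{Mt}.

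Let $p=2$. If $a=n$, then $n\le6$ and $K(1/2)$ is unimodular, so $K$ has a root. Hence $a\le\min(n-1,12-n)$, and then $3^n>2^ah_n$ for every $n\le10$, a contradiction. Let $p$ be odd. The relation $\sum_j(x,\gamma^jx)=0$ shows that $K$ is even, so $\mu\ge4$. But $n$ is even, $\det K\le3^{n/2}$ for $n\le8$, and $\det K\le11$ for $n=10$. This is again a contradiction. Thus $\lambda$ is injective on $C$, so $C$ is cyclic of order $2I$, and its involution is $-w_0$.

Let $\Phi$ be Borcherds' form \cite{Bo} on the cone over the component of the period domain containing $\omega$. By \cite[Section 2.2.1]{KMY}, the function $\Phi^2$ is homogeneous of degree $-8$, is invariant under all isometries preserving that component, and vanishes only on the hyperplanes orthogonal to vectors of norm $1$. Hence $0\ne\Phi^2(\omega)=\Phi^2(\sigma\omega)=\lambda(\sigma)^{-8}\Phi^2(\omega)$, and $I$ divides $4$.
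\end{proof}

\begin{lemma}\label{lem:inj}
If two roots $v,v'$ of $R$ have the same class in $A$, then $v'=\pm v$.
\end{lemma}

\begin{proof}
The vector $(v-v')/2$ lies in $N\cap\omega^\perp$, so its norm $1-(v,v')/2$ is an integer other than $1$ (compare \cite[Section 3]{BG2}).
\end{proof}

\section{Root invariants}\label{s:root}

We prove Theorem~\ref{thm:root}. For an Enriques surface we put, from now on,
\[
S:=\Lambda\cap(R\otimes\Q),\qquad M:=N\cap(R\otimes\Q),\qquad T:=\Lambda\cap R^\perp .
\]
Then $R\subset S\subset M\subset R^\vee$ and $[M:S]\le2$, and $H$ is the $2$-torsion subgroup of $M/R$. Vectors of $S\setminus R$ have integral norm at least $3$, and vectors of $M\setminus S$ have even norm.

\subsection{Necessity}
Condition (b) follows from Lemma~\ref{lem:b}. We claim that $M/R=H$. A non-zero class of odd order lies in $S/R$ and has even norm, so its minimal norm is at least $4$. But every class of odd order in $R^\vee/R$ has minimal norm at most $(\rank R)/3$, as one sees on $A_n$ and $E_6$. Next let $x\in M/R$ have order $4$. Then $2x\in S/R$ is a word of weight at least $3$, supported on components $A_3$, $A_7$, $D_{2k+1}$. Its support must be $3A_3$ or $A_7+A_3$. In both cases $x^2\in\frac14+\frac12\Z$, which is impossible. The claim follows.

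Suppose that $\dim S/R\ge2$. The parity of the weight is additive on $S/R$, so three non-zero words with sum zero have total weight at least $3+3+4$. By \eqref{eq:three} we get $R=10A_1$. Then (b) gives $\dim S/R\ge4$, so we can choose all three words of even weight. Their total weight is at least $12$, contradicting \eqref{eq:three}.

Thus $\dim S/R\le1$ and $\dim H\le2$. By (b) we have $\alpha(R)\le7$, so all weights are at most $7/2$. Hence a non-zero word of $H$ has weight $3$ if it lies in $S/R$, and weight $2$ otherwise. This proves (a). Since $T$ is even if and only if $\kappa\in S+2\Lambda$, it also shows that
\begin{equation}\label{eq:even}
\text{$T$ is even}\iff M\ne S\iff\text{$H$ contains a word of weight $2$.}
\end{equation}

For an odd prime $p$, let $\ell_p$ be the dimension of the radical of $R/pR$. As $R/pR=S/pS$ embeds into $\Lambda/p\Lambda$, we have $\rank R+\ell_p\le12$. The three lattices in (c) have $\rank R+\ell_3=13$, so (c) holds.

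\subsection{Enumeration}
We list the pairs that satisfy (a), (b), (c).

\emph{The case $H=0$.} The numbers of connected diagrams with $\alpha=1,\dots,5$ are $2,2,5,6,4$. So the numbers of all diagrams with $\alpha=0,\dots,5$ are $1,2,5,13,30,61$, and all of them have rank at most $10$. Fourteen diagrams with $\alpha=5$ are obstructed:
\begin{gather*}
5A_2,\ \ 2A_3+A_2,\ \ A_4+A_3+A_2,\ \ 2A_4+A_2,\ \ D_4+2A_2,\ \ D_5+2A_2,\ \ E_6+2A_2,\\
A_6+A_3,\ \ A_6+A_4,\ \ A_7+A_2,\ \ D_7+A_2,\ \ A_8+A_2,\ \ E_8+A_2,\ \ A_{10}.
\end{gather*}
Condition (c) removes two more. This leaves $112-16=96$ pairs.

\emph{Weights $(2)$.} Here $\alpha(R)\le6$. The possible supports of a word of weight $2$ are those of Table~\ref{tab:root} and the obstructed lattice $D_7+A_3$. Each support carries one such word up to symmetry. We add further components subject to $\alpha\le6$ and $\rank R\le10$. Condition (c) removes $A_5+A_1+2A_2$, and (b) removes
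\[
3A_3,\quad 2A_3+A_4,\quad A_7+A_3,\quad D_4+A_3+A_2,\quad D_5+A_3+A_2,\quad D_8+A_2 .
\]
This leaves $58$ pairs.

\emph{Weights $(3)$.} Here $\alpha(R)=6$ and equality holds in \eqref{eq:three} with $y=0$. So $R=\sum A_{2k_j-1}$ with $\sum k_j=6$. We remove $A_{11}$ and the obstructed lattices $3A_3$ and $A_7+A_3$. This leaves $8$ pairs.

\emph{Weights $(2,2,3)$.} Write $H=\{0,y,y',z\}$ with $|z|=3$. Now $\alpha(R)=7$, and again equality holds in \eqref{eq:three}. Let $P,P',Z$ be the sums of the components of type $A$ on which $y',y,z$ vanish, respectively. If there is no component of type $D$, the weights force $Z=A_1$ and $P,P'\in\{3A_1,A_3+A_1,A_5\}$. If there is one, it is $D_4$, $D_6$ or $D_8$. Then $Z=0$, and the weights of $z$ on $P,P'$ are, up to order, $(1,1)$, $(1,\frac12)$ or $(1,0)$, respectively. Two components of type $D$ would give $2D_4+A_1$ or $D_6+D_4$, where some weight is not integral. We remove $2A_5+A_1$ and $D_8+A_3$, which have rank $11$, and the obstructed lattice $D_4+2A_3$. This leaves $10$ pairs.

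\subsection{Sufficiency}\label{ss:suff}
Let $(R,H)$ be one of these $172$ pairs. Put $S=R+\Z z$ if $H$ has a word $z$ of weight $3$, and $S=R$ otherwise. Then $S$ is integral, has no vector of norm $1$, and has the same roots as $R$. We verify the hypotheses of Proposition~\ref{prop:embed}.

Let $p$ be odd. The space $R/pR$ lies in a non-degenerate space of dimension $\rank R+\ell_p$, so $\phi_p$ exists if this number is at most $11$. The only other cases in the list have $p=3$, $\rank R+\ell_3=12$ and
\[
R=4A_2,\quad A_3+3A_2,\quad A_5+2A_2,\quad A_6+2A_2,\quad 2A_3+2A_2,\quad 2A_5 .
\]
Modulo $3$, each $A_2$ or $A_5$ contributes to the enveloping space a non-degenerate part of determinant $-1$ and a hyperbolic plane, while $A_3$ and $A_6$ have determinant $1$. So the enveloping space has determinant $1$ and is isometric to $\Lambda/3\Lambda$.

Let $p=2$. Lemma~\ref{lem:b} gives a map $\xi\colon R/2R\to L/2L$ that preserves $q$ and has kernel $H$. Choose a linear form $\chi$ on $R/2R$ that is $1$ on the words of weight $2$ in $H$ and $0$ on $z$. Put
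\[
\phi_2(v):=\xi(v)+\chi(v)\kappa\qquad(v\in R).
\]
This map preserves norms modulo $4$, and its kernel is $2S$. Suppose that $z$ exists. For a word $y\in H$ of weight $2$, the integer $2(z,y)=(z+y)^2-z^2-y^2$ is odd. So the linear form $v\mapsto(z,v)+\chi(v)$ on $R/2R$ vanishes on $H$, and it equals $(a,\xi(v))$ for some $a\in L$. Put $\phi_2(z):=a+e\pm f$, with the sign for which $a^2\pm1\equiv z^2\bmod 4$.

In either case $\phi_2$ is injective on $S/2S$ and preserves norms modulo $4$. We have $\phi_2(s)=\kappa$ if and only if $s/2$ represents a word of weight $2$ in $H$, and then $s^2\equiv0\bmod8$. So we obtain a primitive embedding $S\subset\Lambda$ with $M/R=H$.

Choose a very general $\omega\in T\otimes\C$ with $\omega^2=0$ and $(\omega,\bar\omega)<0$. (If $\rank T=2$, take any non-zero isotropic vector.) Then $\Lambda\cap\omega^\perp=S$, so $\omega$ is the period of an Enriques surface with root invariant $(R,H)$. This proves Theorem~\ref{thm:root}. \qed

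If $\rank R\le9$, this surface has $I=1$, since a very general $\omega$ is an eigenvector of no isometry of $T$ other than $\pm1$.

\section{The index}\label{s:index}

We prove Theorem~\ref{thm:index}.

\subsection{A complex structure on $\Lambda$}

\begin{proposition}\label{prop:J}
If $I$ is even, there is an element $J\in\Gamma$ with $\lambda(J)=i$ and $J^2=-1$.
\end{proposition}

\begin{proof}
Among the elements $\tau\in\Gamma$ with $\lambda(\tau)=i$ and $\tau^4=1$, such as $\sigma^{I/2}$, choose one for which $F:=\Ker(\tau^2-1)\subset\Lambda$ has minimal rank $n$. The element $-\tau^2\in W$ is $-1$ on $F$ and $1$ on $F^\perp$. So it is a product of reflections in roots of $F$. The lattice $R_F$ generated by the roots of $F$ therefore has rank $n$, and $-1\in W(R_F)$. Its components are of types $A_1,D_{2k},E_7,E_8$.

Multiply $\tau$ by an element of $W(R_F)$ so that it preserves a set of simple roots of $R_F$. Then $\tau^2|F$ lies in $W(R_F)$ and preserves this set, so it is still the identity. If $\tau|F\ne1$, then $\tau$ exchanges two orthogonal roots $v,v'$. The element $\tau s_v$ has square $-1$ on their span and agrees with $\tau$ on the complement, contradicting minimality. So $\tau|F=1$. If $R_F$ contained $D_4$, we could lower $n$ by multiplying $\tau$ by an element of $W(D_4)$ with square $-1$ on $D_4$. Hence $R_F=nA_1$, with basis $v_1,\dots,v_n$.

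Now $\tau$ acts trivially on the discriminant group of $F^\perp$. For $x\in(F^\perp)^\vee$ we get $x^2=(x,x-\tau x)\in\Z$. Hence all vectors of $F^\vee$ have integral norm too. The vector $\rho=\frac12\sum v_j$ satisfies $(\rho,x)\equiv x^2\bmod\Z$ for $x\in R_F^\vee$, so $\rho\in F$. Suppose that $n>0$. Non-zero words in $F/R_F$ have weight at least $3$, and $n\le10$. So $n\ge6$ and $F/R_F=\{0,\rho\}$. Then $|F^\vee/F|=2^{n-2}\ge16$, whereas Lemma~\ref{lem:parity} for $F^\perp$ gives $|F^\vee/F|\le2^{(12-n)/2}\le8$. Thus $n=0$.
\end{proof}

\subsection{Necessary conditions for even index}\label{ss:nec2}
Let $I$ be even. If $J$ preserves a component of $R$, this component has even rank, and $-1$ is a square in its orthogonal group. So it is $D_4$, $D_6$, $D_8$ or $E_8$; the lattice $D_{10}$ does not occur by Theorem~\ref{thm:root}. The identity $(x,Jx)=0$ shows that $J$ fixes all words of such a $D_4$ or $D_8$, and exchanges the two words of weight $3/2$ of such a $D_6$. The other components are exchanged in pairs.

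Moreover $J$ preserves $H$. Among the $172$ root invariants, these conditions leave the $27$ in the column $I=2$ of Table~\ref{tab:index}, together with $(D_4+2A_1,0)$ and $(D_8,0)$. In the last two cases $\rank T=6,4$, and the cokernel of $1-J$ on $T^\vee/T\cong R^\vee/R$ has order $8,4$, respectively. So $T$ is even by Lemma~\ref{lem:parity}, contradicting \eqref{eq:even}. The same lemma shows that $J$ exchanges the two components if $R=2D_4$.

\subsection{Necessary conditions for index $4$}\label{ss:nec4}
Let $I=4$. Then $J\in\sigma^2W$, and $\sigma^4=-1$ on $T$. Components moved by $J$ lie in $\sigma$-orbits of length $4$. A component $D_6$ cannot occur, since $\sigma^2$ would act trivially on its diagram. This leaves the six pairs in the column $I=4$ of Table~\ref{tab:index}, together with $D_8$ and $4A_1$ with $H\neq0$.

For $D_8$, the element $\sigma$ fixes the non-zero word of $H$, so it is trivial on the group $T^\vee/T\cong R^\vee/R$ of order $4$. This contradicts Lemma~\ref{lem:parity} with $d=4$. For $R=D_4$, the same lemma and \eqref{eq:even} show that $\sigma$ acts on the diagram as a transposition. For $R=D_4+4A_1$, each word of weight $2$ in $H$ involves two of the four cyclically permuted components $A_1$. So $\sigma$ exchanges these two words, and again it acts on the diagram of $D_4$ as a transposition.

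In all remaining cases
\begin{equation}\label{eq:gamma4}
\text{there is an element $\gamma\in\sigma W$ with $\gamma^4=-1$.}
\end{equation}
It suffices to arrange this on $R$. On $4A_1$ and $4A_2$, multiply $\sigma$ by the longest element of one component. On $D_4$, take the signed permutation $(x_1,x_2,x_3,x_4)\mapsto(-x_4,x_1,x_2,x_3)$ in suitable coordinates. On $E_8$, take the product of two such permutations, which lies in $W(D_8)$.

Finally let $R=4A_1$ and $H\ne0$. For a root $v$, the vector $(1+\gamma+\gamma^2+\gamma^3)v$ is characteristic. So $v\equiv u\bmod\varpi$ by \eqref{eq:u}. This is impossible, since $h(v,v)=2$ while $h(u,u)\equiv1\bmod\varpi$.

\subsection{Existence for index $4$}
Let $d=4$, and equip $\OO^3$ with the form $h=\mathrm{diag}(1,1,1+\sqrt2)$. The underlying lattice is odd unimodular of signature $(10,2)$, so we identify it with $\Lambda$. Let $S$ be a primitive positive definite $\OO$-sublattice without vectors of norm $1$. Take a very general $\omega$ with $(\omega,\bar\omega)<0$ in an eigenspace of $\zeta$ on $S^\perp\otimes\C$. The Galois conjugates of this eigenspace span $S^\perp\otimes\C$, so $\Lambda\cap\omega^\perp=S$. Hence $\omega$ is the period of a surface of index $4$. The vectors
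\[
v_1=(1,1-\zeta,1-\sqrt2),\qquad v_2=(\zeta^{-1},1,0),\qquad v_3=(1,0,1)
\]
satisfy
\[
h(v_1,v_1)=h(v_2,v_2)=2,\quad h(v_2,v_1)=1,\quad h(v_3,v_3)=2+\sqrt2,\quad h(v_3,v_1)=0 .
\]
Thus $0$, $\OO v_1$, $\OO v_1+\OO v_2$ and $\OO v_3$ are primitive sublattices isometric to $0$, $4A_1$, $4A_2$ and $D_4$. The lattice $\OO v_3+\OO v_1=D_4+4A_1$ has index $2$ in its primitive closure. The extra class $(v_3-v_1)/\varpi$ is a $\zeta$-invariant word that is non-zero on both summands, so it has weight $3$. This realizes five of the six types. For $R=E_8$, argue in the same way with $\Lambda\cong E_8\oplus\OO$, where $\OO$ carries the form $1+\sqrt2$.

\subsection{Existence for index $2$}
We first show that \emph{every} surface with $R=2A_3+2A_2$, $2A_5$, $2D_5$ or $D_8+2A_1$ has index $2$. In these cases $S^\vee/S\cong(\Z/n)^2$ with $n=12,3,4,2$, respectively. This group has an orthogonal basis $x_1,x_2$ whose members are exchanged by a symmetry of the diagram. (In the last case, $x_j$ is the sum of the word of weight $1$ of $D_8$ and the non-zero word of the $j$th $A_1$.) Every map $x_1\mapsto a_1x_2$, $x_2\mapsto a_2x_1$ with $a_1^2\equiv a_2^2\equiv1\bmod n$ is induced by a symmetry of the diagram preserving $S$.

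The lattice $T$ has rank $2$ and discriminant group $(\Z/n)^2$, so $T\cong\langle-n\rangle\oplus\langle-n\rangle$. Its rotation $j$ by a right angle induces an isometry of $S^\vee/S$ with square $-1$ that sends each element to an orthogonal one. This isometry must be $x_1\mapsto ax_2$, $x_2\mapsto-ax_1$ with $a^2\equiv1$. So $j$ extends to an element of $\Gamma$ with $\lambda=\pm i$. Hence $I$ is even, and $I=2$ by Section~\ref{ss:nec4}.

The other types are obtained by deformation. Start from a surface of even index. Let $R'$ be the lattice generated by the roots in a $J$-stable subspace of $R\otimes\Q$, and assume $\rank R'\le8$. The $i$-eigenspace $V$ of $J$ on $R'^\perp\otimes\C$ contains $\omega$. A very general $\omega'\in V$ near $\omega$ satisfies $\Lambda\cap\omega'^\perp=\Lambda\cap(R'\otimes\Q)$. An isometry with eigenvector $\omega'$ acts on $V$ by a scalar, and this scalar lies in $\Q(i)$. So $\omega'$ is the period of a surface of type $(R',H',2)$, where $H'$ consists of the words of $H$ that have a representative in $R'\otimes\Q$. We apply this as follows.
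\begin{itemize}
\item In $2A_5$, take $R'=R_1+JR_1$ for a proper subdiagram $R_1$ of one component. This gives $6A_1$ and $2A_3+2A_1$ with weights $(3)$, and the first eight entries of the row $H=0$.
\item In $2D_5$, do the same with the subdiagrams that contain the ends of both short arms. This gives $\{4A_1\}$, $\{4A_1\}+2A_1$, $\{4A_1\}+2A_2$, $\{2A_3\}$, $\{2A_3\}+2A_1$ and $\{2D_4\}$.
\item In $D_8+2A_1$, choose standard coordinate vectors $\epsilon_k$ for $D_8$ with $J\epsilon_{2k-1}=\epsilon_{2k}$. The first $4$, $6$ or $8$ coordinates give $D_4$, $D_6$ and $\{D_8\}$. Adding $2A_1$ to the first two gives $\{D_4+2A_1\}$ and $\{D_6+2A_1\}$. Adding $\epsilon_5-\epsilon_7$ and $\epsilon_6-\epsilon_8$ to $D_4+2A_1$ gives $D_4+4A_1$.
\item In a surface of type $(E_8,0,4)$, take $R'=E_8$.
\end{itemize}
Thus all $27$ types occur. Index $1$ occurs whenever $\rank R\le9$ by Section~\ref{ss:suff}. It occurs for the remaining root invariants of rank $10$ because Section~\ref{ss:nec2} excludes an even index for them. This proves Theorem~\ref{thm:index}. \qed

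\section{Proofs of Theorems~\ref{thm:vol} and~\ref{thm:rigid}}\label{s:proofs}

\subsection{The volume}
By Proposition~\ref{prop:Gamma} we have $|\Gamma|=2I\,|W|$. So Proposition~\ref{prop:torelli} gives the formula of Theorem~\ref{thm:vol}. To find $c$, we compute the group $K=\Ker(\Gamma\to\OG(A))$, which has order $2c=|K\cap W|\cdot|\lambda(K)|$. By Lemma~\ref{lem:inj}, an element of $K$ acts on each component of $R$ as $\pm1$.

A non-trivial element of $K\cap W$ is therefore $-1$ on a sum $R'\neq0$ of components and $1$ on $R'^\perp$. Put $M'=N\cap(R'\otimes\Q)$. The orthogonal projection of $\Lambda_0=N^\vee$ to $R'\otimes\Q$ is $M'^\vee$. So such an isometry is trivial on $A$ if and only if $M'^\vee\subset M'$.

Assume this inclusion. If $M'/R'$ had order $4$, it would equal $H$, on which the discriminant bilinear form is non-degenerate. The inclusion would then force $R'^\vee/R'=H$. This is impossible, because each of $A_1$, $D_{2k}$, $E_7$ has a non-zero word of weight less than $2$. So $[M':R']\le2$. Then $M'$ is integral, hence unimodular. It has rank at most $10$ and no vector of norm $1$, so $M'\cong E_8$. Thus either $R'=E_8$, or $R'$ is $D_8$ or $E_7+A_1$ and is the support of a word of $H$.

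Conversely, in these cases $M'\cong E_8$ and $-1\in W(R')$, so we do get an element of $K\cap W$. The product of two distinct elements of this kind would be $-1$ on a non-zero lattice of rank at most $4$. Hence $|K\cap W|\le2$, with equality exactly in the cases just listed.

Next suppose that $\gamma\in K$ has $\lambda(\gamma)=\pm i$. Then $-\gamma^2\in K\cap W$ is $-1$ on all of $R$. So $R=0$, or $R$ is one of the three lattices $R'$ above. On $T$ we have $\gamma^2=-1$, so $1-\gamma$ has rank $\frac12\rank T\in\{2,6\}$ on $T/2T$. But $1-\gamma$ maps $T\cap\Lambda_0$ into $2N$, whose image in $\Lambda/2\Lambda$ is a line. So this rank is at most $2$, and at most $1$ if $T$ is even. By \eqref{eq:even}, only $R=E_8$ is possible. If $\gamma\in K$ had $\lambda(\gamma)$ of order $8$, then again $R=E_8$, and $1-\gamma$ would have rank $3$ on $T/2T$. This is impossible.

Conversely let $R=E_8$ and let $I$ be even. Then $\Lambda=E_8\oplus T$, and $\gamma=1\oplus J|T$ lies in $\Gamma$. The complement of $E_8/2E_8$ in $A$ is a hyperbolic plane. Since $(x,Jx)=0$, the isometry $\gamma$ does not exchange the two non-zero isotropic vectors of this plane. So $\gamma\in K$ and $|\lambda(K)|=4$. This determines $c$ in all cases.

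It remains to evaluate $I\,|W(R)|/c=2^am$ on the $201$ types. The middle column of Table~\ref{tab:vol} lists the lattices $R$ of Theorem~\ref{thm:root}, sorted by the odd part $m$ of $|W(R)|$. Inserting the values of $I$ from Theorem~\ref{thm:index} and the values of $c$ gives the last column, which has $111$ entries. The largest value of $2^am$ is $2^{14}\cdot42525=|W(E_8)|$. It is attained only by $(E_8+A_1,0,1)$ and $(E_8,0,4)$. \qed

\subsection{The nef cone}
We prove Theorem~\ref{thm:rigid}\,(1). Primes denote the objects attached to $Y'$. An isomorphism $(R,H)\cong(R',H')$ induces an isometry between the images of $R$ and $R'$ in $A$ and $A'$. By Witt's theorem it extends to an isometry $\bar\phi\colon A\to A'$, which maps $\overline\Delta$ onto $\overline\Delta'$. Lift $\bar\phi$ to an isometry $\phi\colon S_Y\to S_{Y'}$ respecting the positive cones. Then $\phi$ maps $\Delta(Y)$ onto $\Delta(Y')$. After composition with an element of $W(Y')$, it maps $\Nef_Y$ onto $\Nef_{Y'}$.

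Conversely, the walls of $\Nef_Y$ determine $W(Y)$ and $\Delta(Y)$. They also determine $\overline\Delta$, since every vector of $A$ with $q=1$ is the class of a $(-2)$-vector. So an isometry of nef cones gives an isometry $\bar\phi\colon A\to A'$ with $\bar\phi(\overline\Delta)=\overline\Delta'$. Lift the images of the simple roots of $R$ to roots of $R'$. Since the Dynkin diagram is a forest, the signs of the lifts can be chosen so that we get an isometric map $R\to R'$ compatible with $\bar\phi$. By Lemma~\ref{lem:inj} its image contains all roots of $R'$. So it is an isomorphism, and it maps $H$ onto $H'$. \qed

\subsection{The automorphism group}
We prove Theorem~\ref{thm:rigid}\,(2). The action of $\Aut(Y)$ on $(S_Y,\Nef_Y)$ determines $(R,H)$, $c$ and the volume. By Theorem~\ref{thm:vol} it determines $I$.

Conversely let $Y$ and $Y'$ have the same type. It suffices to find an isometry $\bar\phi\colon A\to A'$ with $\bar\phi(\overline\Delta)=\overline\Delta'$ that is equivariant for some isomorphism $\Gamma/\{\pm1\}\cong\Gamma'/\{\pm1\}$. Indeed, a lift $\phi$ as above is then equivariant for an isomorphism $\mathcal G\cong\mathcal G'$. We compose with an element of $\mathcal G'$ that maps $\phi(\Nef_Y)$ to $\Nef_{Y'}$, and apply Proposition~\ref{prop:torelli}.

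If $I=1$, then $\Gamma/\{\pm1\}=W$, and the isometry $\bar\phi$ from part (1) has the required property.

Let $I>1$. By Proposition~\ref{prop:J} and \eqref{eq:gamma4}, there are $\gamma\in\sigma W$ and $\gamma'\in\sigma'W'$ with $\gamma^I=\gamma'^I=-1$. The relation $\sigma^I=-w_0$ and Sections~\ref{ss:nec2} and~\ref{ss:nec4} determine the action of $\sigma$ on the diagram up to the following choices: the grouping of isomorphic components into cycles, the identifications along each cycle, and, for $I=4$, the transposition of $D_4$. For each entry of Table~\ref{tab:index}, all choices preserving $H$ are conjugate under the symmetries of the diagram that preserve $H$. So we may identify $(R,H)$ with $(R',H')$ in such a way that $\sigma|R=\sigma'|R$.

Now $\gamma|R$ and $\gamma'|R$ lie in the same coset of $W$ in $\OG(R)$. Each has an eigenvector with eigenvalue $\exp(\pi i/I)$ on no mirror, because the Galois conjugates of that eigenspace span $R\otimes\C$. By Springer's theorem on regular elements \cite[Theorem 6.4]{Sp}, any two elements of a coset with this property are conjugate under $W$. Since $W$ acts trivially on $R^\vee/R$, we obtain an isomorphism $(R,H)\cong(R',H')$ that conjugates $\gamma$ to $\gamma'$.

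This isomorphism maps $S$ onto $S'$ and $M$ onto $M'$. The characteristic vectors of $\Lambda$ lying in $S$ are the doubles of the vectors of $M\setminus S$, so Proposition~\ref{prop:witt} applies. It gives an isometry of $\Lambda\otimes\Z_2$ that maps $R$ onto $R'$ and conjugates $\Gamma=\langle W,\gamma\rangle$ to $\Gamma'=\langle W',\gamma'\rangle$. The induced map $A\to A'$ is the required $\bar\phi$. \qed

\section{Examples}\label{s:ex}

\subsection{The $(\tau,\bar\tau)$-generic surfaces}
These surfaces have $R=R_\tau$, $I=1$ and no word of weight $3$ in $H$, and Theorem~\ref{thm:vol} reduces to \cite[Theorem 1.18]{BS}. The $155$ geometric rows of \cite[Table 1.1]{BS} give $142$ distinct root invariants. Theorem~\ref{thm:root} has exactly four further root invariants with $1\le\rank R\le9$ and no word of weight $3$. Their lattices are
\[
A_4+2A_2+A_1,\qquad 2A_2+4A_1,\qquad A_3+2A_2+2A_1,\qquad D_5+A_2+2A_1 .
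\]
None of them embeds into $S_Y$, by the list in~\cite{Sh}, so they are not realized by configurations of smooth rational curves.

\subsection{The maximal root systems}
Inspection of Table~\ref{tab:vol} shows that its $143$ diagrams are the subdiagrams of fourteen maximal ones. Seven of these,
\[
E_8+A_1,\quad D_9,\quad D_8+2A_1,\quad 2D_5,\quad E_7+A_2+A_1,\quad E_6+A_4,\quad A_9+A_1,
\]
belong to the surfaces I--VII with finite automorphism group \cite{Ni,Ko}. For I and II, Theorem~\ref{thm:vol} gives the volumes $\BP/|W(E_8)|$ and $\BP/|W(D_9)|$, in agreement with \cite[Section 7.4]{BS}. The surfaces III and IV have index $2$, so they violate the hypothesis of \cite[Theorem 3.4]{BS}. The other seven maximal diagrams are
\begin{gather*}
2A_5,\quad A_7+A_2+A_1,\quad A_6+2A_2,\quad A_5+A_4+A_1,\\
A_5+A_3+2A_1,\quad D_6+A_3+A_1,\quad 2A_3+2A_2 .
\end{gather*}

\subsection{Surfaces with $R=E_8$}
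The three types with $R=E_8$ have the same nef cone. Passing from $I=1$ to $I=2$ doubles the group of numerically trivial automorphisms and leaves the volume $134912$ unchanged. For $I=4$ the volume drops to the minimum $67456$. Compare the member of the Barth--Peters family with an automorphism of order $8$ found by Martin--Mezzedimi--Veniani \cite[Section 3]{MMV}.

\end{document}
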